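# The Dolbeault lemma fails in Hilbert space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $q\ge1$ there is a $\bar\partial$-closed $C^\infty$ $(0,q)$-form on $\ell^2$ that is exact on no nonempty open set. Its derivatives can be made to obey any prescribed bounds $M_k$ with $(M_k/k!)^{1/k}\to\infty$, so the real analytic Dolbeault isomorphism theorem is optimal. The smooth Dolbeault lemma also fails in every infinite-dimensional Banach space with a smooth bump function, and the Newlander–Nirenberg theorem fails for Hilbert manifolds. In the opposite direction, we solve the $\bar\partial$-equation locally in all degrees on $\mathcal L_1$-spaces. Thus, in each degree, $\bar\partial$ is locally solvable on an infinite-dimensional $L^p$-space exactly when $p=1$.

## 1. Introduction

Let $X$ be a complex Banach space and $f$ a smooth $(0,q)$-form on $X$ with $\bar\partial f=0$ and $q\ge1$. Is the equation $\bar\partial u=f$ locally solvable? In finite dimensions it is, by the Dolbeault lemma. Together with partitions of unity, this gives the isomorphism $H^q(\Omega,\mathcal O)\cong H^{0,q}_{\bar\partial}(\Omega)$.

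### Previous results

**Positive results.** Lempert [L2] solved the equation for Lipschitz $(0,1)$-forms on balls of $\ell^1$. Defant and Zerhusen [DZ] extended local solvability for $(0,1)$-forms to $\mathcal L_1$-spaces. Closed real analytic forms are locally exact in every Banach space [L1, Proposition 3.2]. Simon [S] proved the Dolbeault isomorphism for real analytic forms in spaces with an unconditional basis; see also [PS]. The groups $H^q(\Omega,\mathcal O)$ vanish for pseudoconvex $\Omega$ if $X$ has an unconditional basis [L3], or just a Schauder basis [P2].

In Hilbert space, solutions are known on certain non-open subsets [R] and in Gaussian $L^2$ spaces [YZ, WYZ]. These results do not give locally bounded solutions on open sets.

**Negative results.** Coeuré found a closed $(0,1)$-form of class $C^1$ on $\ell^2$ that is nowhere exact (see [M]). Lempert gave examples of class $C^{p-1}$ on $\ell^p$ for integer $p$ [L2, §9]. Patyi [P1] obtained a $C^\infty$ example on a specially constructed space, an $\ell^1$-sum of finite-dimensional $\ell^p$-spaces with $p\to\infty$.

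The space $\ell^1$ has no smooth partitions of unity. Lempert therefore wrote [L2, §1] that "it would be of great importance to explore the solvability of the $\bar\partial$ equation in Banach spaces that do admit smooth partitions of unity, in particular in Hilbert spaces". To my knowledge, the $C^\infty$ problem in Hilbert space has remained open in every degree. For $q\ge2$, I know of no earlier local solvability theorem for general smooth forms in any infinite-dimensional Banach space.

### New results

A *weak solution* of $\bar\partial u=f$ is a locally bounded $(0,q-1)$-form $u$ whose pullback to each finite-dimensional complex affine subspace is continuous and solves the equation in the sense of distributions. Every $C^1$ solution is a weak solution.

Let $M=(M_k)_{k\ge0}$ be any sequence of positive numbers with
$$(M_k/k!)^{1/k}\to\infty. \tag{1.1}$$

**Theorem A.** *For every $q\ge1$ there is a closed $C^\infty$ $(0,q)$-form $f$ on $\ell^2$ such that*
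$$\sup_{\|x\|\le R}\|D^kf(x)\|\le C_RM_k\qquad(k\ge0,\ R>0), \tag{1.2}$$
*and $\bar\partial u=f$ has no weak solution on any nonempty open set.*

This covers the Gevrey classes $M_k=k!^s$, $s>1$, and even quasianalytic classes such as $M_k=k!\log^k(k+e)$. If instead $M_k=C^kk!$, then (1.2) makes $f$ real analytic, and $f$ is exact on $\ell^2$ by [S] and [L3].

More generally, let $\mathcal Z^q(X)$ be the Fréchet space of closed $C^\infty$ $(0,q)$-forms on $X$ with every derivative bounded on bounded sets. Let $\mathcal Z^q_M(X)$ be the Fréchet space of those satisfying (1.2), with the best constants $C_R$ as seminorms.

**Theorem B.** *Let $q\ge1$, and let $X$ be an infinite-dimensional Banach space satisfying one of the following conditions.*

* *(a) $X$ has nontrivial type (for example, $L^p$ with $1<p<\infty$).*
* *(b) $X$ has no finite cotype (for example, $c_0$, $C[0,1]$ or $L^\infty$).*
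* *(c) $X$ is a rearrangement invariant Banach function space on $[0,1]$, in the sense of [BS], and $X\ne L^1$ as a set.*

*Let $\mathcal Z=\mathcal Z^q(X)$. In case (a) one may also take $\mathcal Z=\mathcal Z^q_M(X)$.*

*Then for each $x_0\in X$, the forms in $\mathcal Z$ that have a weak solution near $x_0$ form a meagre subspace of infinite codimension. In particular, the smooth Dolbeault group $H^{0,q}_{\bar\partial}(\Omega)$ is infinite-dimensional for every nonempty open $\Omega\subset X$. If $X$ is separable, a residual set of forms in $\mathcal Z$ have no weak solution on any nonempty open set.*

Theorem A is a special case of Theorem B(a).

Recall that $X$ is an $\mathcal L_{1,\lambda}$-space if each finite-dimensional subspace lies in a finite-dimensional subspace that is $\lambda$-isomorphic to some $\ell_1^n$. Every $L^1$-space has this property for all $\lambda>1$. Write $C_b^m$ for the $C^m$ forms whose derivatives of each order from $0$ to $m$ are bounded.

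**Theorem C.** *Let $X$ be an $\mathcal L_{1,\lambda}$-space, $q\ge1$ and $1\le m\le\infty$. If $f$ is a closed $(0,q)$-form of class $C_b^{m+2}$ on the open unit ball, then $\bar\partial u=f$ has a solution of class $C_b^m$ on $\{\|x\|<1/(32\lambda)\}$.*

An arbitrary closed $C^\infty$ form on such a space therefore has local $C^m$ solutions for every finite $m$. The neighborhood provided by Theorem C may depend on $m$, unless all derivatives of $f$ are bounded on a single ball.

**Corollary D.**

1. *For every nonempty pseudoconvex open $\Omega\subset\ell^2$ and every $q\ge1$, the groups $H^q(\Omega,\mathcal O)$ and $H^{0,q}_{\bar\partial}(\Omega)$ are not isomorphic.*
2. *Suppose $X$ has a nonzero $C^2$ function with bounded support, and fix $q\ge1$. The smooth Dolbeault lemma holds on $X$ in degree $(0,q)$ if and only if $\dim X<\infty$.*
3. *Let $X$ be an infinite-dimensional $L^p$-space, $1\le p\le\infty$, and fix $q\ge1$. Every closed $C^\infty$ $(0,q)$-form has local $C^1$ solutions if and only if $p=1$. Among rearrangement invariant spaces on $[0,1]$, this property characterizes $L^1$.*
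4. *There is a $C^\infty$ almost complex structure on $\ell^2$ with vanishing Nijenhuis tensor that admits a holomorphic chart near no point.*

### The idea

The space $\mathbb C^n$ contains exponentially many almost orthogonal unit vectors $v_j$. Let $\chi$ vanish for $|\zeta|\le\varepsilon$ and equal $1$ for $|\zeta|\ge2\varepsilon$, and put
$$w(z)=\sum_j\sigma_j\langle z,v_j\rangle^d\chi(\langle z,v_j\rangle),\qquad|\sigma_j|=1.$$
At each point of a fixed ball only boundedly many terms are nonzero. So $\bar\partial w$ and each of its derivatives are $O((2\varepsilon)^d)$. But the values $w(v_j)=\sigma_j$ are arbitrary, and there are too many of them to be matched by a polynomial of degree $d$. For suitable $\sigma_j$, therefore, $w$ is far from every holomorphic function.

Modifying powers of linear functionals goes back to Coeuré's example, and assembling finite-dimensional obstructions is the strategy of [P1]. The new ingredients are the overcomplete system $(v_j)$, and an extremal argument with Gaussian smoothing that gives all degrees and the sharp regularity. Theorem C is proved by a contraction argument modeled on the Nagumo–Walter proof of the Cauchy–Kovalevskaya theorem [W].

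## 2. Conventions

A $(0,q)$-form is a map into the Banach space of bounded alternating $q$-forms on $X$ that are conjugate-linear in each argument. The derivatives $D^k$ are real Fréchet derivatives with their multilinear norms. With $\bar D_\xi=\frac12(D_\xi+iD_{i\xi})$,
$$\bar\partial f(\xi_0,\dots,\xi_q)=\sum_j(-1)^j(\bar D_{\xi_j}f)(\xi_0,\dots,\widehat{\xi_j},\dots,\xi_q). \tag{2.1}$$
Wedge products of $1$-forms are given by determinants.

We use the Cauchy–Pompeiu formula, in which $dm$ is area measure:
$$\psi(0)=\frac1{2\pi}\int_0^{2\pi}\psi(he^{i\theta})\,d\theta-\frac1\pi\int_{|\zeta|<h}\frac{\psi_{\bar\zeta}(\zeta)}{\zeta}\,dm. \tag{2.2}$$
For a $C^1$ function $w$ it gives
$$\Big|w(x)-\frac1{2\pi}\int_0^{2\pi}w(x+e^{i\theta}y)\,d\theta\Big|\le2\|y\|\sup_{|\zeta|\le1}\|\bar\partial w(x+\zeta y)\|. \tag{2.3}$$

## 3. The finite-dimensional obstruction

In this section we use the normalized expressions
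$$\|z\|_p=\Big(\frac1n\sum_k|z_k|^p\Big)^{1/p},\qquad\langle z,v\rangle=\frac1n\sum_kz_k\bar v_k\qquad(z,v\in\mathbb C^n).$$
Call a sequence of normed spaces $E_n=(\mathbb C^n,\|\cdot\|)$ *admissible* if it has the following two properties.

* **(A1)** $\|z\|_1\le\|z\|\le\|z\|_\infty$.
* **(A2)** For every $\varepsilon>0$ there is $\tau\ge1$, independent of $n$, such that each $z$ with $\|z\|\le2$ splits as $z'+z''$ with $\|z'\|_2\le\tau$ and $\|z''\|_1\le\varepsilon/2$.

The norms $\|\cdot\|_2$ and $\|\cdot\|_\infty$ are admissible, with $\tau=2$ and $z''=0$. Only the first is needed for Theorem A.

Fix an admissible sequence, and fix Hilbert norms $|\cdot|$ on $E_n$ with
$$\|z\|\le|z|\le\kappa_n\|z\|.$$
If $\|\cdot\|=\|\cdot\|_2$, take $|z|=\|z\|$ and $\kappa_n=1$. Otherwise take the unnormalized Euclidean norm and $\kappa_n=n$. Let $B$ denote the closed unit ball of $E_n$.

**Lemma 3.1.** *For every $L\ge1$ there is an integer $K\ge1$ such that the following holds for all large $d$, with $n=Kd$. There is a complex measure $\mu$ on $B$ of total variation at most $1$, satisfying $\mu(w(e^{i\theta}\,\cdot))=e^{id\theta}\mu(w)$ for continuous $w$, such that*
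$$A:=\sup\Big\{|\mu(w)|:\ w\in C^\infty(E_n),\ \sup_{2B}\|\bar\partial w\|\le1\Big\}$$
*satisfies $L^d\le A<\infty$.*

*Proof.* Put $\varepsilon=1/(4L)$, take $\tau$ from (A2), and put $\delta=\varepsilon^2/(8\tau^2)<\varepsilon$. Choose $K$ with $e(K+1)\le e^{K\delta^2/4}$. Then
$$N:=\binom{n+d}{d}\le(e(K+1))^d\le e^{n\delta^2/4}.$$

*The vectors.* For independent uniform $v,v'\in\{\pm1\}^n$, Hoeffding's inequality gives $\mathbb P(|\langle v,v'\rangle|>\delta)\le2e^{-n\delta^2/2}$. Since $N(N-1)e^{-n\delta^2/2}<1$, there are $v_1,\dots,v_N\in\{\pm1\}^n\subset B$ with
$$|\langle v_j,v_l\rangle|\le\delta\qquad(j\ne l).$$
We claim that
$$\#\{j:|\langle z,v_j\rangle|\ge\varepsilon\}\le1/\delta\qquad(z\in2B). \tag{3.1}$$
Suppose there are $s\ge1$ such indices. Split $z$ as in (A2). Each of these indices satisfies $|\langle z',v_j\rangle|\ge\varepsilon/2$. Summing over them with suitable unimodular coefficients $\omega_j$ gives
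$$\frac{s\varepsilon}2\le\Big|\Big\langle z',\sum\omega_jv_j\Big\rangle\Big|\le\tau\sqrt{s+s^2\delta}.$$
Squaring yields $2s\delta\le1+s\delta$, which proves (3.1).

*The measure.* The holomorphic $d$-homogeneous polynomials on $\mathbb C^n$ form a space of dimension $\binom{n+d-1}{d}<N$. So there are numbers $a_j$ with $\sum|a_j|=1$ and $\sum a_jP(v_j)=0$ for all such polynomials $P$. Define
$$\mu(w)=\sum_j\frac{a_j}{2\pi}\int_0^{2\pi}e^{-id\theta}w(e^{i\theta}v_j)\,d\theta.$$
This measure has the stated variation and symmetry. By homogeneous expansion, it annihilates every function holomorphic in the interior of $2B$.

*The lower bound.* Fix $\chi\in C^\infty(\mathbb C)$, independent of $d$, with $\chi=0$ for $|\zeta|\le\varepsilon$ and $\chi=1$ for $|\zeta|\ge2\varepsilon$. Choose $|\sigma_j|=1$ with $\sigma_ja_j=|a_j|$, and set
$$w(z)=\sum_j\sigma_j\langle z,v_j\rangle^d\chi(\langle z,v_j\rangle).$$
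Since $\delta<\varepsilon$ and $2\varepsilon<1$, we have $w(e^{i\theta}v_j)=\sigma_je^{id\theta}$. Hence $\mu(w)=1$.

The functionals $\langle\cdot,v_j\rangle$ have norm at most $1$ by (A1), and $\chi_{\bar\zeta}$ is supported in $\varepsilon\le|\zeta|\le2\varepsilon$. Thus (3.1) gives
$$\sup_{2B}\|\bar\partial w\|\le\delta^{-1}(2\varepsilon)^d\sup|\chi_{\bar\zeta}|\le L^{-d}$$
for large $d$. So $A\ge L^d$.

*Finiteness.* Let $w$ be any function allowed in the definition of $A$. Hörmander's $L^2$ theorem [H, Theorem 4.4.2] applies to the bounded convex domain $\operatorname{int}(2B)$. It gives $\tilde w$ with $\bar\partial\tilde w=\bar\partial w$ and $\|\tilde w\|_{L^2}\le C$, where $C$ depends only on $E_n$. The difference $w-\tilde w$ is holomorphic, so $\tilde w$ is smooth and $\mu(w)=\mu(\tilde w)$. Averaging (2.3) over $y\in\frac12B$ bounds $\sup_B|\tilde w|$ in terms of $E_n$ alone. Thus $A<\infty$. ∎

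We need no upper estimate for $A$. What we need is a function that nearly attains $A$ and satisfies analytic estimates.

**Lemma 3.2.** *In Lemma 3.1, suppose $A\ge40\cdot4^d$. Then there is $w\in C^\infty(E_n)$ with $|\mu(w)|\ge A/4$ and*
$$\|D^k\bar\partial w(x)\|\le5\,(6+2\|x\|)^d\,k!\,(4\sqrt K\,\kappa_n)^k\qquad(x\in E_n,\ k\ge0). \tag{3.2}$$

*Proof.* Choose $w_0\in C^\infty(E_n)$ with $\sup_{2B}\|\bar\partial w_0\|\le1$ and $|\mu(w_0)|\ge A/2$. Both properties persist when we replace $w_0(z)$ by $\frac1{2\pi}\int_0^{2\pi}e^{-id\theta}w_0(e^{i\theta}z)\,d\theta$. So we may assume $w_0(e^{i\theta}z)=e^{id\theta}w_0(z)$. Differentiating in $\theta$ gives
$$\partial w_0(z)(z)-\bar\partial w_0(z)(z)=d\cdot w_0(z).$$
Consequently, for real $r>0$,
$$\frac{\partial}{\partial r}\big[r^dw_0(z/r)\big]=-2r^{d-1}\,\bar\partial w_0(z/r)(z/r). \tag{3.3}$$

*Step 1: a global bound.* Let $\rho$ be the convolution of $\max(1,\|z\|-\frac12)$ with a smooth probability density supported in $\frac12B$. Then $\rho$ is smooth and $1$-Lipschitz, and
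$$\max(1,\|z\|-1)\le\rho(z)\le\max(1,\|z\|).$$
In particular $\rho=1$ on $B$, and $z/\rho(z)\in2B$ for all $z$.

Put $w_1(z)=\rho(z)^dw_0(z/\rho(z))$. Then $\mu(w_1)=\mu(w_0)$, and $w_1$ and $Dw_1$ have polynomial growth. By (3.3),
$$\bar\partial w_1(z)=\rho^{d-1}\,\bar\partial w_0(z/\rho)-2\rho^{d-1}\,\big[\bar\partial w_0(z/\rho)(z/\rho)\big]\,\bar\partial\rho.$$
Therefore
$$\|\bar\partial w_1(z)\|\le5(1+\|z\|)^{d-1}\qquad(z\in E_n). \tag{3.4}$$

*Step 2: smoothing.* Let $y$ be a Gaussian vector in $E_n$ with density proportional to $e^{-n|y|^2}$. Set $w(x)=\mathbb E\,w_1(x+y)$. Since $d\le n$,
$$\mathbb E|y|^{2d}=n^{-d}\,n(n+1)\cdots(n+d-1)\le2^d.$$
Minkowski's inequality then gives
$$\big(\mathbb E(c+|y|)^{2d}\big)^{1/2}\le(c+2)^d\qquad(c\ge0). \tag{3.5}$$
The law of $y$ is invariant under multiplication by $e^{i\theta}$. So (2.3), (3.4) and (3.5) show that, for $x\in B$,
$$|w(x)-w_1(x)|\le10\,\mathbb E(2+|y|)^d\le10\cdot4^d\le A/4.$$
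Hence $|\mu(w)|\ge A/4$.

*Step 3: derivatives.* Fix $h\ne0$. The variable $\gamma=\sqrt{2n}\operatorname{Re}(y,h)/|h|$ is standard normal, where $(\cdot,\cdot)$ is the inner product of $|\cdot|$. Translating the Gaussian density gives, for real $s$,
$$\bar\partial w(x+sh)=\mathbb E\big[\bar\partial w_1(x+y)\,e^{t\gamma-t^2/2}\big],\qquad t=s\sqrt{2n}\,|h|.$$
The $k$th derivative of $e^{t\gamma-t^2/2}$ at $t=0$ is the Hermite polynomial $H_k(\gamma)$, and $\mathbb EH_k(\gamma)^2=k!$. By the Cauchy–Schwarz inequality, (3.4) and (3.5),
$$\|D^k\bar\partial w(x)(h,\dots,h)\|\le5(3+\|x\|)^d\sqrt{k!}\,(2Kd)^{k/2}\kappa_n^k\|h\|^k.$$
Now $d^{k/2}\le e^{d/2}\sqrt{k!}\le2^d\sqrt{k!}$, and polarization costs a factor at most $k^k/k!\le e^k$. Since $e\sqrt2<4$, this proves (3.2). ∎

Give $E_n^q$ the maximum of the norms of its $q$ components.

**Proposition 3.3.** *Given $q\ge1$ and $\eta>0$, there are an integer $K$ and a number $b>0$ such that the following holds for all large $d$, with $n=Kd$. There are a $(0,q)$-form $F=\bar\partial G$ on $E_n^q$, with $G$ smooth, and a bounded linear functional $T$ on the continuous $(0,q)$-forms on $(2B)^q$, such that:*

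1. *$\|D^kF(z)\|\le\eta^d(3+\|z\|)^{qd}\,k!\,(b\kappa_n)^k$ for all $z$ and $k$.*
2. *$|T(F)|\ge2$.*
3. *If $u$ is a continuous $(0,q-1)$-form on $\{\|z\|<3\}$ whose distributional $\bar\partial u$ is continuous, then $|T(\bar\partial u)|\le\sup\|u\|$.*

*Proof.* Apply Lemma 3.1 with $L=\max(5,2^{q+1}/\eta)$. For large $d$, Lemma 3.2 applies and provides a function $w$.

Regard $(0,1)$-forms as functions of $(x,\xi)\in2B\times B$. By the definition of $A$, the map $\bar\partial v\mapsto\mu(v)$ is a well-defined functional of norm $A$ on a subspace of $C(2B\times B)$. The Hahn–Banach and Riesz theorems give a measure $\nu$ on $2B\times B$, of total variation $A$, such that
$$\int\bar\partial v(x)(\xi)\,d\nu(x,\xi)=\mu(v) \tag{3.6}$$
for all functions $v$ smooth near $2B$.

Let $\iota_a:E_n\to E_n^q$ and $\pi_a:E_n^q\to E_n$ be the coordinate inclusions and projections. Define
$$T(f)=\frac1{qA^{q-1}}\int f(x_1,\dots,x_q)(\iota_1\xi_1,\dots,\iota_q\xi_q)\prod_{a=1}^qd\nu(x_a,\xi_a).$$

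To prove (3), first let $u$ be smooth near $(2B)^q$, and expand $\bar\partial u$ into the $q$ terms of (2.1). In the term containing $\bar D_{\iota_a\xi_a}$, integrate first in $(x_a,\xi_a)$. By (3.6), the result is $\mu$ applied to a function bounded by $\sup\|u\|$. The other integrations contribute at most $A^{q-1}$. Thus $|T(\bar\partial u)|\le\sup\|u\|$.

For general $u$, apply this to mollifications of $u$. They obey the same supremum bound, and their $\bar\partial$ converges to $\bar\partial u$ uniformly on $(2B)^q$.

Now set
$$F=c\;\bar\partial(w\circ\pi_1)\wedge\dots\wedge\bar\partial(w\circ\pi_q),\qquad c=\frac{\eta^d}{q!\,5^q\,2^{qd}}.$$
This form is $\bar\partial$ of a smooth form. Leibniz's rule and (3.2) give
$$\|D^kF(z)\|\le c\,q!\,5^q(6+2\|z\|)^{qd}\,k!\,(4\sqrt K\kappa_n)^k\binom{k+q-1}{k}.$$
The binomial coefficient is at most $q^k$, so (1) holds with $b=4q\sqrt K$. Finally,
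$$|T(F)|=\frac{c\,|\mu(w)|^q}{qA^{q-1}}\ge\frac{cA}{q4^q}\ge\frac{2^d}{q\cdot q!\cdot20^q}.$$
This gives (2) for large $d$. ∎

## 4. Proof of Theorems A and B

### Complemented subspaces

In each case of Theorem B there are an admissible sequence $(E_n)$, a constant $\Lambda$, and linear maps
$$S_n:E_n^q\to X,\quad Q_n:X\to E_n^q,\qquad Q_nS_n=\mathrm{id},\quad\|S_n\|\le1,\quad\|Q_n\|\le\Lambda. \tag{4.1}$$

**(a)** An infinite-dimensional space of nontrivial type contains uniformly complemented, uniformly isomorphic copies of all $\ell_2^n$. This is the theorem of Pisier [Pi] and Figiel–Tomczak-Jaegermann [FT]; see [DJT, Chapters 13 and 19]. For $X=\ell^2$ it is obvious. Take $E_n=(\mathbb C^n,\|\cdot\|_2)$, so that $\kappa_n=1$.

**(b)** By the Maurey–Pisier theorem [DJT, Chapter 14], $X$ contains uniformly isomorphic copies of all $\ell_\infty^n$. They are uniformly complemented by the Hahn–Banach theorem. Take $E_n=\ell_\infty^n$.

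**(c)** We use basic facts from [BS, Chapters 1 and 2]. Normalize $\|1\|_X=1$, and let $E_n\subset X$ consist of the step functions on $n$ equal intervals. Then (A1) holds.

Let $X'$ be the associate space, and put $\omega(t)=\|1_{[0,t]}\|_{X'}$. If $\inf_{t>0}\omega(t)>0$, then $X'=L^\infty$ and $X=X''=L^1$. So $\omega(t)\to0$ as $t\to0$. For $\|z\|\le2$ and $\tau\ge2$, the set $\{|z|>\tau\}$ has measure at most $2/\tau$. Hence
$$\|z1_{\{|z|>\tau\}}\|_1\le2\omega(2/\tau),$$
which proves (A2).

Compressing a function into an interval of length $1/q$ multiplies its norm by a factor between $1/q$ and $1$. So concatenation identifies $E_n^q$ with $E_{qn}$ with distortion at most $q^2$. Conditional expectation is a norm one projection of $X$ onto $E_{qn}$. This gives (4.1).

### Small forms with a large obstruction

Fix $x_0\in X$. For each integer $j\ge1$, apply Proposition 3.3 with $\eta=\frac12(3+j^2\Lambda)^{-q}$. This fixes $K$ and $b$; the degree $d=d(j)$ will be chosen below. Put
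$$\Phi_j(x)=jQ_n(x-x_0),\qquad\Psi_j(z)=x_0+S_nz/j,$$
and define
$$f_j=\Phi_j^*F,\qquad T_j(f)=T(\Psi_j^*f).$$
Each $T_j$ is a continuous linear functional on $\mathcal Z$. Since $\Phi_j\circ\Psi_j=\mathrm{id}$,
$$|T_j(f_j)|\ge2. \tag{4.2}$$

Estimate (1) of Proposition 3.3 shows that $f_j\in\mathcal Z$. For $\mathcal Z^q_M$ this uses $\kappa_n=1$ and (1.1). The same estimate gives
$$\sup_{\|x-x_0\|\le j}\|D^kf_j(x)\|\le2^{-d}(j\Lambda)^q\,k!\,(j\Lambda b\kappa_n)^k. \tag{4.3}$$

If $\mathcal Z=\mathcal Z^q(X)$, use $\kappa_n\le Kd$ to choose $d$ so large that the right side is at most $1/j$ for all $k\le j$.

If $\mathcal Z=\mathcal Z^q_M(X)$, then $\kappa_n=1$, and $\sup_kk!(j\Lambda b)^k/M_k<\infty$ by (1.1). Choose $d$ so large that the right side is at most $M_k/j$ for all $k$.

In either case,
$$f_j\to0\quad\text{in }\mathcal Z. \tag{4.4}$$

### The category argument

Let
$$V=\{f\in\mathcal Z:\sup_j|T_j(f)|<\infty\},\qquad C=\{f\in\mathcal Z:\sup_j|T_j(f)|\le1\}.$$
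Suppose $f$ has a weak solution $u$ near $x_0$. Then $u$ is bounded on a ball about $x_0$. For large $j$, the forms $\Psi_j^*u$ are defined on $\{\|z\|<3\}$ and are bounded independently of $j$. By Proposition 3.3(3), $f\in V$. In particular every $f_j=\bar\partial\Phi_j^*G$ lies in $V$.

Let $W\subset\mathcal Z$ be a finite-dimensional subspace with $W\cap V=\{0\}$, and let $B_W$ be its closed unit ball in some norm. The set $C+B_W$ is closed and absolutely convex.

Suppose it has an interior point. Then it is a neighborhood of $0$, so it contains $f_j$ for large $j$ by (4.4). Since $f_j\in V$, $C\subset V$ and $W\cap V=\{0\}$, it follows that $f_j\in C$. This contradicts (4.2).

Hence $V+W=\bigcup_{m\ge1}m(C+B_W)$ is meagre. Taking $W=\{0\}$ shows that $V$ is meagre. By Baire's theorem $V+W\ne\mathcal Z$ for every such $W$, so $V$ has infinite codimension.

If $x_0\in\Omega$, the kernel of the restriction map $\mathcal Z\to H^{0,q}_{\bar\partial}(\Omega)$ lies in $V$. So this group is infinite-dimensional. If $X$ is separable, remove the meagre sets $V$ corresponding to a countable dense set of points $x_0$. The remaining forms have no weak solution on any nonempty open set. ∎

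## 5. Solving the equation on $\mathcal L_1$-spaces

Write $\|f\|_{C^k}=\max_{l\le k}\sup\|D^lf\|$. In this section $\ell_1^n$ has its usual norm $\sum|z_j|$ and unit vectors $e_j$.

**Proposition 5.1.** *Let $q\ge1$, and let $f$ be a closed $(0,q)$-form of class $C_b^2$ on the open unit ball of $\ell_1^n$. There is a $C^1$ solution of $\bar\partial u=f$ on $U=\{\|z\|<1/32\}$, depending linearly on $f$, with the following property. For every $k\ge0$ such that $f\in C_b^{k+1}$, we have $u\in C_b^k$ and*
$$\sup_U\|D^ku\|\le4\cdot32^k\,k!\,\|f\|_{C^{k+1}}.$$

*Proof.* Put $r=1/32$. For forms on $U$, set
$$|\psi|_k=\max_{l\le k}\frac{r^l}{l!}\sup_U\|D^l\psi\|.$$
By Leibniz's rule,
$$\Big\|D^l\sum_jz_j\psi_j\Big\|\le r\max_j\|D^l\psi_j\|+l\max_j\|D^{l-1}\psi_j\|.$$
Hence
$$\Big|\sum_jz_j\psi_j\Big|_k\le2r\max_j|\psi_j|_k, \tag{5.1}$$
and likewise with $\bar z_j$ in place of $z_j$. This is the only special property of the $\ell_1$ norm that we use.

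*Step 1: a contraction.* For $a\in\ell_1^n$ and $0\le t\le1$, put
$$\Delta(a,t)=1-\|a\|-t/2,\qquad\Pi=\{(a,t):\Delta(a,t)>0\}.$$
Consider families $\psi(a,t)$ of $(0,p)$-forms on $U$, indexed by $\Pi$, whose $z$-derivatives of order at most $k$ are continuous on $\Pi\times U$. Those for which
$$N_k(\psi)=\sup_\Pi\Delta(a,t)\,|\psi(a,t)|_k$$
is finite form a Banach space $Y_k^p$. With $h=\Delta(a,t)/2$, define
$$\mathcal C_j\psi(a,t)=\frac1{2\pi h}\int_0^{2\pi}e^{-i\theta}\psi(a+he^{i\theta}e_j,t)\,d\theta,\qquad\mathcal K\psi(a,t)=\int_0^t\sum_jz_j\,\mathcal C_j\psi(a,s)\,ds.$$
On the circle of integration, $\Delta$ is at least $\Delta(a,t)/2$. So $|\mathcal C_j\psi(a,t)|_k\le4N_k(\psi)\Delta(a,t)^{-2}$. Also
$$\int_0^t\Delta(a,s)^{-2}\,ds\le\frac2{\Delta(a,t)}.$$
Together with (5.1), this gives
$$N_k(\mathcal K\psi)\le16r\,N_k(\psi)=\tfrac12N_k(\psi). \tag{5.2}$$

From now on $\bar\partial$ acts in the variable $z$. It maps $Y_1^p$ boundedly into $Y_0^{p+1}$. It commutes with $\mathcal K$, because the functions $z_j$ are holomorphic.

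*Step 2: an integral equation.* If $(a,t)\in\Pi$ and $z\in U$, then $\|a+tz\|<1$. Define
$$\phi(a,t)(z)=t^qf(a+tz),\qquad\beta_j(a,t)(z)=t^{q-1}f(a+tz)(e_j,\cdot,\dots,\cdot),$$
with $t^0=1$. Applying (2.1) to $\bar\partial f=0$ with $\xi_0=e_j$ gives
$$\frac{\partial\phi}{\partial\bar a_j}=\bar\partial\beta_j. \tag{5.3}$$
Moreover, $\sum_jd\bar z_j\wedge\beta_j=qt^{q-1}f(a+tz)$. So the chain rule and (5.3) give
$$\frac{\partial\phi}{\partial t}=\sum_jz_j\frac{\partial\phi}{\partial a_j}+\bar\partial\sum_j\bar z_j\beta_j. \tag{5.4}$$

For a $C^2$ function $\psi$ near the disc $|\zeta|\le h$, we have
$$\psi_\zeta(0)=\frac1{2\pi h}\int_0^{2\pi}e^{-i\theta}\psi(he^{i\theta})\,d\theta-\frac1\pi\int_{|\zeta|<h}\frac{\psi_{\bar\zeta}(\zeta)-\psi_{\bar\zeta}(0)}{\zeta^2}\,dm.$$
This is (2.2) for the Lipschitz function $(\psi(\zeta)-\psi(0)-\psi_{\bar\zeta}(0)\bar\zeta)/\zeta$. Apply it to $\zeta\mapsto\phi(a+\zeta e_j,t)$ with $h=\Delta(a,t)/2$. By (5.3),
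$$\frac{\partial\phi}{\partial a_j}=\mathcal C_j\phi+\bar\partial c_j,\qquad c_j(a,t)=-\frac1\pi\int_{|\zeta|<h}\frac{\beta_j(a+\zeta e_j,t)-\beta_j(a,t)}{\zeta^2}\,dm.$$
Insert this into (5.4) and integrate in $t$. Since $\phi(a,0)=0$, we obtain
$$\phi=\mathcal K\phi+\bar\partial g,\qquad g(a,t)=\int_0^t\sum_j\big(z_jc_j(a,s)+\bar z_j\beta_j(a,s)\big)\,ds. \tag{5.5}$$

*Step 3: the solution.* Suppose $H=\|f\|_{C^{k+1}}<\infty$. Then
$$|\beta_j(a,t)|_k\le H,\qquad|\beta_j(a+\zeta e_j,t)-\beta_j(a,t)|_k\le H|\zeta|.$$
By dominated convergence, the $z$-derivatives of $c_j$ up to order $k$ may be taken under the integral and are jointly continuous. Also $|c_j(a,t)|_k\le2hH\le H$. By (5.1), $g\in Y_k^{q-1}$ and $N_k(g)\le4rH\le H$.

By (5.2), the series $v=\sum_{l\ge0}\mathcal K^lg$ converges in $Y_k^{q-1}$, with $N_k(v)\le2H$. The series does not depend on $k$. Taking $k=1$, and using (5.5) and $\phi\in Y_0^q$, we get
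$$\bar\partial v=(1-\mathcal K)^{-1}\bar\partial g=\phi.$$
Set $u=v(0,1)$. Then $\bar\partial u=\phi(0,1)=f$ on $U$. Since $\Delta(0,1)=\frac12$, we have $|u|_k\le4H$. ∎

**Proof of Theorem C.** Let $\mathcal E$ be the family of finite-dimensional subspaces of $X$ that are $\lambda$-isomorphic to some $\ell_1^n$. It is directed by inclusion, and its union is $X$. On each $E\in\mathcal E$ choose an $\ell_1$ norm with $\|x\|\le\|x\|_E\le\lambda\|x\|$.

Let $U=\{x\in X:\|x\|<1/(32\lambda)\}$. Proposition 5.1 gives solutions of $\bar\partial u_E=f|_E$ on $U\cap E$. For each finite $k\le m+1$, they satisfy $\|D^ku_E\|\le C_k$ in the norm of $X$, with $C_k$ independent of $E$.

Choose an ultrafilter on $\mathcal E$ containing all the sets $\{E:E\supset E_0\}$. Along this ultrafilter, define for $x\in U$
$$u^{(k)}(x)(h_1,\dots,h_k;\xi_1,\dots,\xi_{q-1})=\lim_ED^ku_E(x)(h_1,\dots,h_k;\xi_1,\dots,\xi_{q-1}).$$
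These are multilinear forms of norm at most $C_k$. The mean value inequality passes to the limit, so $u^{(k)}$ is Lipschitz for $k\le m$. Taylor's inequality also passes to the limit. For $k<m$ and $x,x+h\in U$, it gives
$$\|u^{(k)}(x+h)-u^{(k)}(x)-u^{(k+1)}(x)(h,\cdot)\|\le C_{k+2}\|h\|^2.$$
Thus $u=u^{(0)}$ is a $(0,q-1)$-form of class $C_b^m$, with $D^ku=u^{(k)}$. Passing to the limit in (2.1) gives $\bar\partial u=f$. ∎

## 6. Proof of Corollary D

**(1)** We have $H^q(\Omega,\mathcal O)=0$ by [L3], whereas $H^{0,q}_{\bar\partial}(\Omega)$ is infinite-dimensional by Theorem B.

**(2)** By a theorem of Fabian, Whitfield and Zizler [DGZ, §V.3], a real Banach space with a $C^2$ bump function either contains $c_0$ or is superreflexive. In the first case it has no finite cotype, and in the second it has nontrivial type. Type and cotype depend only on the underlying real space. So Theorem B applies whenever $\dim X=\infty$. The finite-dimensional case is classical.

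**(3)** A $C^\infty$ form is of class $C_b^3$ on a small ball about each point. After rescaling, Theorem C gives local $C^1$ solutions on $L^1$-spaces. Theorem B covers all the other cases.

**(4)** We follow Patyi's construction [P1, Theorem 3.1]. Take $f$ from Theorem A with $q=1$. On $\ell^2\times\mathbb C\cong\ell^2$ define
$$J_{(x,t)}(\xi,\tau)=\big(i\xi,\ i\tau+2if(x)(\xi)\big).$$
Since $f(x)$ is conjugate-linear, $J^2=-1$.

For each finite-dimensional subspace $E\subset\ell^2$, write $f|_E=\bar\partial u_E$ with $u_E$ smooth. Then $(x,t)\mapsto(x,t+u_E(x))$ is a holomorphic chart on the $J$-invariant submanifold $E\times\mathbb C$. Any point and any two tangent vectors lie in such a submanifold. So the Nijenhuis tensor of $J$ vanishes.

Suppose there were a holomorphic chart near some point. Composing it with a linear functional gives a $J$-holomorphic function $h$ with $\partial h/\partial t\ne0$ at that point. By the implicit function theorem, a level set of $h$ is locally a $C^1$ graph $t=-u(x)$. Its tangent spaces are $J$-invariant, which means that
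$$-iD_\xi u+2if(\xi)=-D_{i\xi}u.$$
This is the equation $\bar\partial u=f$, contrary to Theorem A. ∎
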